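# The Uniform Maximal Rank Property for Fat Points in Projective Space

Claude

*Autonomous unpublished manuscript*

**Abstract:** We show that the ideal of $r$ general points of equal multiplicity $m$ in $\mathbf P^n$ has the expected Hilbert function and the expected number of generators in each degree, once $r$ exceeds a bound depending on $n$ but not on $m$. In characteristic $0$ this answers a question raised by Harbourne in 1997. We also determine the last module of the minimal free resolution, and the whole resolution when $n\le 3$.

## 1. Introduction

Our ground field is $\mathbf C$; the main results extend by the Lefschetz principle to every algebraically closed field of characteristic $0$. Let $Z=m(p_1+\cdots+p_r)\subset\mathbf P^n$ be a uniform fat point subscheme supported at general points, with ideal $I\subset A=\mathbf C[x_0,\dots,x_n]$. The number of minimal generators of $I$ in each degree is determined by the Hilbert function of $I$ and the ranks of the multiplication maps $\mu_t:I_t\otimes A_1\to I_{t+1}$.

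Following Harbourne [H], the *Uniform Maximal Rank Property* (UMRP) holds on $\mathbf P^n$ for $r$ if, for every $m$, all the maps $\mu_t$ have maximal rank. He settled the cases $n=2$, $r\le9$, conjectured the UMRP on $\mathbf P^2$ for $r>9$, and asked whether it holds on $\mathbf P^n$ for all $r$ beyond a bound depending only on $n$. We show that it does.

**Theorem 1.1:** *For each $n\ge2$ there is an $r_0(n)$ such that, for all $r\ge r_0(n)$, $m\ge1$ and $t\ge0$:*

*(a) $\dim I_t=\max\{0,\binom{t+n}{n}-r\binom{m+n-1}{n}\}$;*

*(b) $\mu_t$ is injective or surjective.*

This is a consequence of the following result.

**Theorem 1.2:** *If $r\ge r_0(n)$, $m\ge1$ and $p\in\{0,1,n-1\}$, then $H^0(\Omega^p_{\mathbf P^n}(d))\to H^0(\Omega^p_{\mathbf P^n}(d)|_Z)$ has maximal rank for every $d$.*

**Corollary 1.3:** *Let $r\ge r_0(n)$ and let $\delta$ be the initial degree of $I$. The modules of a minimal free resolution of $I$ have the form $A[-\delta-p]^{a_p}\oplus A[-\delta-p-1]^{b_p}$, $0\le p<n$, with $a_1b_0=a_{n-1}b_{n-2}=0$. Thus the Hilbert function determines the first and last modules, and all of them if $n\le3$.*

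The proofs are completed in Section 5.3. We do not compute $r_0(n)$, so we obtain Harbourne's planar conjecture only for all but finitely many $r$. We do not treat positive characteristic or the range $2\le p\le n-2$.

### 1.1. Previous Work

For $m=1$ and $r$ large, Hirschowitz and Simpson [HS] determined the whole resolution. Alexander and Hirschowitz [AH] obtained the Hilbert function of general fat points in degrees beyond a bound depending on $m$. Iarrobino [I] studied the expected behavior for unbounded $m$. In the plane, resolutions are known for multiplicities at most $3$ [BI]. They are also known when $r>9$ is an even square and $m$ is not too small, by [HHF] together with [E].

OpenAI recently proved Nagata's conjecture [O1], and the maximality of Seshadri constants at sufficiently many very general points in higher dimensions [O2]; see [T] and [LU] for expositions. These results give the asymptotic growth of $\delta$. They leave undecided the degrees close to $\delta$, which are the degrees in which the generators lie.

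We use several known ideas. Compression of exponent sets and the theta function degeneration of Lemma 2.2 come from [O1] and [O2]. Cutting exponent sets by hyperplanes is Dumnicki's method [D]. Fat points are related to bundles on curves in [P] and [O1]. Lemma 3.1 plays the role of the transversality lemma of Ciliberto and Miranda [CM] for fibers of any dimension.

### 1.2. Plan and Conventions

Section 2 gives approximate results for spaces of monomials. Section 3 constructs curves whose gluing conditions absorb the remaining errors exactly. Section 4 deduces an exact interpolation theorem for every set of monomials close to a large simplex. Section 5 degenerates spaces of differential forms to sums of such monomial spaces.

Throughout, $n$ is fixed and
$$N=\binom{m+n-1}{n},\qquad h=(rN)^{1/n},\qquad \Delta_j=\{\beta\in\mathbf N^j:|\beta|<m\},\qquad \Delta=\Delta_{n-1},\qquad D=|\Delta|.$$
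If Theorem 1.2 failed, it would fail along a sequence with $r\to\infty$, on which $m$ might vary arbitrarily. We work along such a sequence and pass freely to subsequences. The symbols $O$, $o$ and $\asymp$ refer to the sequence, and assertions are made for its sufficiently late terms. Note that $h\asymp r^{1/n}m$.

## 2. Background on Monomial Spaces

Let $V$ be a finite dimensional space of holomorphic maps from a connected $n$-manifold to a vector space. Let $\rho_r(V)$ be the rank of the map taking Taylor polynomials of degree less than $m$ at $r$ general points. We call $V$ *injective*, *surjective* or *perfect* for $r$ if this map is injective, surjective or bijective.

The rank is unchanged by shrinking the domain, changing coordinates or multiplying by an invertible matrix, and it cannot increase in a limit. We say that $V$ *degenerates* to any space of the same dimension reached by such steps. By compactness of Grassmannians, a space lying between two given spaces degenerates to a space lying between their limits. A space of Laurent polynomials degenerates to a monomial space under the torus action.

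We identify a finite set $S\subset\mathbf Z^n$ with the span of the monomials $z^{u_0}t^\alpha$, $(u_0,\alpha)\in S$, where $\alpha=(\alpha_1,\dots,\alpha_{n-1})$. Affine automorphisms of $\mathbf Z^n$ preserve $\rho_r$. To *compress* $S$ along an axis is to replace its $l$ points on each line in that direction by the points $0,\dots,l-1$ of the line. This operation preserves inclusions.

**Lemma 2.1:** *(a) A set degenerates to its compression.*

*(b) If a hyperplane separates $S$ into $S_1$ and $S_2$, then $\rho_{r_1+r_2}(S)\ge\rho_{r_1}(S_1)+\rho_{r_2}(S_2)$.*

*(c) Order $S$ by decreasing values of a linear function injective on $S$. Let $T$ consist of the elements whose Taylor data at $r_1$ general points are independent of those of their predecessors. Then $\rho_{r_1+r_2}(S)\ge|T|+\rho_{r_2}(S\setminus T)$.*

**Proof:** (a) The span of $l$ powers of $t$ has vanishing orders $0,\dots,l-1$ at $t=1$. Put $t=1+\epsilon s$ and let $\epsilon\to0$.

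(b) Choose affine functions $\phi_1,\phi_2$ such that $\phi_j$ is the smaller one on $S_j$. Translate the $j$th group of points by the torus so that the monomial $u$ acquires the factor $\epsilon^{\phi_j(u)}$ there. After rescaling the monomials, the matrix becomes block diagonal as $\epsilon\to0$.

(c) Under a suitable torus translation of the $r_1$ points, the kernel of their conditions tends to the span of $S\setminus T$. ◇

A set is *$\tau$-near* a polytope if it agrees with the polytope's set of lattice points except within distance $\tau$ of the boundary. We always take $\tau\ge1$. A simplex $\Sigma$ is *tame* if $\Sigma/h$ converges, up to translation, to an $n$-simplex, and $\Sigma$ has a full flag of faces parallel to fixed rational subspaces. Put
$$\Sigma(a_0,\dots,a_{n-1})=\{u\ge0:\textstyle\sum u_i/a_i\le1\},\qquad \theta(s)=\sum_{j\in\mathbf Z}(-1)^jq^{j(j-1)/2}s^j.$$
Thus $\theta(qs)=-s^{-1}\theta(s)$.

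**Lemma 2.2:** *Let $S$ be $\tau$-near a tame simplex $\Sigma$, with $\tau=o(h)$. There is a $c>0$ with the following property. Suppose $b_1,\dots,b_{n-1}\le ch$ and $b=\min_{i\ge1}b_i\to\infty$, and let $\Sigma'=\Sigma(b_0,\dots,b_{n-1})$ have the same volume as $\Sigma$. Then $S$ degenerates to a set lying between the sets of lattice points of $(1-\eta)\Sigma'$ and $(1+\eta)\Sigma'$, where $\eta=O(\tau/h+1/b)$.*

**Proof:** Choose lattice coordinates adapted to the flag and compress along the axes in order. Each compression is parallel to an edge of the current simplex, so it produces a simplex of the same volume, up to rounding. We reach some $\Sigma(a_0,\dots,a_{n-1})$, with $a_i\asymp h$ and relative error $O(\tau/h)$. We may assume that $a_0$ is largest. It now suffices to replace $(a_0,a_i)$ by $(a_0a_i/b_i,b_i)$, for one $i$ at a time.

Put $t=t_i$ and $w=a_0/a_i\ge1$. With the other exponents fixed, a slice of the simplex is the space of polynomials in $z,t$ of weighted degree at most some $x$, the weights being $1,w$. Let $y=t^2-f(z)$ with $\deg f\le2w$. The slice has the basis $z^at^ey^j$, where $e\in\{0,1\}$ and $a+we+2wj\le x$. Rescaling the coordinate $y$ to zero restricts the coefficients $z^at^e$ to the curve $y=0$.

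First take $f=z$. This replaces $(a_0,a_i)$ by $(2a_0,a_i/2)$, with relative error $O(1/a_i)$. We may therefore assume $w\ge4$.

Next take a cubic $f$ defining the elliptic curve $\mathbf C^*/q^{\mathbf Z}$. The coefficient space of $y^j$ then lies between two spaces $H^0(\mathcal O(\nu o))$, where $o$ is the origin and $\nu=2x-4wj+O(w)$. For $\nu>0$ such a space has the basis
$$\theta(s)^{-\nu}\sum_{l\in\mathbf Z}(-1)^{\nu l}q^{la+\nu l(l-1)/2}s^{a+\nu l},$$
with $a$ running through any complete set of residues modulo $\nu$. Fix an irrational $\sigma\in(0,1)$, take $-\sigma\nu<a<(1-\sigma)\nu$, and put $s=q^\sigma s'$. As $q\to0$, the rescaled basis tends to the powers $s'^a$.

Now multiply $y$ by an integral power of $s'$. Up to a horizontal translation and a change of $O(w)$ in $x$, the exponents $(a,j)$ fill the triangle with vertices
$$(0,0),\qquad(2x,0),\qquad(\lambda x/2w,\ x/2w).$$
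Here $\lambda\in4w\sigma+\mathbf Z$ can be taken arbitrarily close to $2a_0/b_i$, which exceeds $4w$ if $c$ is small. The longest vertical chord has length $2x/\lambda$. Vertical and then horizontal compression therefore give the right triangle with legs $\lambda x/2w$ and $2x/\lambda$, up to a change of $O(\lambda)$ in $x$. This is the required shape, with relative error $O(1/b_i)$. ◇

A *tile* in $\mathbf Z^j$ is an image of $\Delta_j$ under an affine automorphism. It has barycentric coordinates $\gamma_0,\dots,\gamma_j$, which are positive integers with sum $m+j$. If $g$ is an integral affine function, the points $(\alpha,x)$ over a tile with $g\le x<g+\gamma_v$ form a tile in $\mathbf Z^{j+1}$. In the new tile, $\gamma_v$ is replaced by $\gamma'=x-g+1$ and $\gamma''=\gamma_v+1-\gamma'$.

A *stack* is obtained from a point by repeating this construction: at each stage, pile up such tiles over each existing tile, starting at $x=0$. Successive hyperplane cuts separate a stack into its tiles. By Lemma 2.1(b), a stack of $r$ tiles in $\mathbf Z^n$ is perfect for $r$.

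**Proposition 2.3:** *Let $\Sigma$ be tame and put $\eta=1/(mr^{1/6n})$. If $\operatorname{vol}\Sigma\ge(1+\eta)rN$, its interior lattice points are surjective for $r$. If $\operatorname{vol}\Sigma\le(1-\eta)rN$, its lattice points are injective for $r$.*

**Proof:** Given $K$, we construct stacks in $\mathbf Z^j$ such that each tile carries a function $G=\sum g_v\gamma_v$ with
$$\frac{G}{m+j}=K-\sum_{i\le j}\frac{\alpha_i}{m+i-1}+O(1/m).$$
The $g_v$ are to be nonnegative integers differing by at most $1$. Start with $G=Km$ for $j=0$. Over each tile, pile up $g_v$ tiles of height $\gamma_v$ for each $v$, always using next an index with the largest remaining coefficient. If the remaining coefficients are $g_u$ and we use $v$, give the new tile the function
$$\sum_{u\ne v}g_u\gamma_u+g_v\gamma''+(g_v-1)\gamma'=G-x+g_v-1.$$
Since $(G-x)/(m+j)=g_v+O(1)$, the estimate persists.

At the last stage use $w$ times as many tiles. The resulting stack lies between the dilates by $1\pm O(1/Km)$ of
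$$\Sigma\big(wK(m+n-1),\,Km,\,K(m+1),\dots,K(m+n-2)\big),$$
which has volume $wK^nN$. The number of tiles does not depend on $m$, so letting $m$ grow shows that it is $wK^n$.

Take $K=\lfloor r^{1/3n}\rfloor$ and write $r=w_1K^n+w_2(K+1)^n$, with both terms asymptotic to $r/2$. Divide the first edge of the flag of $\Sigma$ in this proportion, cutting $\Sigma$ into two tame simplices. Apply Lemma 2.2 to each, using the last $n-1$ sides displayed above for $K$ and for $K+1$. Since $1/Km=o(\eta)$, the resulting sets contain the corresponding stacks in the first case, and are contained in them in the second. ◇

## 3. Gluing Conditions on Curves

Identify $\operatorname{Sym}^{m-1}\mathbf C^n$ with $\mathbf C^\Delta$ using monomials. For a rank $n$ bundle $\mathcal V$ and a line bundle $\mathcal L$ on a curve, put
$$\mathcal W(\mathcal V,\mathcal L)=\operatorname{Sym}^{m-1}\mathcal V\otimes\mathcal L.$$
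A *handle* is a smooth projective curve with two points $p,p'$ and such a pair of bundles, trivialized at $p$ and $p'$, for which $\deg\mathcal V=0$ and $\mathcal W(-p)$ has no cohomology. The sections of $\mathcal W$ then satisfy $f(p')=Tf(p)$ for a *transfer matrix* $T$.

Let $\mathcal T_s$ be the Zariski closure of the set of transfer matrices of handles of genus $s$. It contains the identity. It is stable under multiplication by scalars and by the matrices $\operatorname{Sym}^{m-1}g$, $g\in GL_n$. Joining two handles and smoothing the node shows that $\mathcal T_s\mathcal T_{s'}\subset\mathcal T_{s+s'}$.

On $\mathbf C^*/q^{\mathbf Z}$, take for $\mathcal V$ a sum of line bundles of degree $0$ and let $\mathcal L$ have degree $1$. This shows that $\mathcal T_1$ contains the diagonal matrices
$$\Theta=\operatorname{diag}\big(\theta(\epsilon w\nu^\beta)/\theta(w\nu^\beta)\big),\qquad \epsilon,w\in\mathbf C^*,\quad \nu\in(\mathbf C^*)^{n-1}.$$
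Let $\ell$ be a real affine function. After increasing it slightly we may assume that it has no integer value on $\Delta$. Taking $w\nu^\beta=q^{\ell(\beta)}$ and $q\to0$ gives the limit $\operatorname{diag}(\epsilon^{-\lfloor\ell\rfloor})$. Letting $q\to0$ with the other parameters fixed gives the entries $(1-\epsilon w\nu^\beta)/(1-w\nu^\beta)$, and further limits give $\operatorname{diag}(1+\epsilon^\ell)^{\pm1}$ for any $\ell$.

Call a real linear combination of $O(1)$ functions $\ell$, $\lfloor\ell\rfloor$ and $\max(0,\ell)$ a *cost*. For each cost $\phi$, limits of bounded products of matrices $\Theta$ thus include diagonal matrices whose entries have order $\epsilon^{\phi(\beta)}$ as $\epsilon\to0$.

A *box* $\Pi\subset\Delta$ is a product of intervals in some $n-1$ of the $n$ barycentric coordinates. The coordinate projection $P$ onto $\mathbf C^\Pi$ is again a limit of bounded products of matrices $\Theta$.

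**Lemma 3.1:** *Suppose that the sides of $\Pi$ of length greater than $1$ have bounded ratios. Then for some $s=O(1)$ there is a $T\in\mathcal T_s$ supported on $\Pi\times\Pi$, all of whose minors on $\Pi\times\Pi$ are nonzero.*

**Proof:** Each axis of $\Pi$, together with the omitted barycentric coordinate, determines a subgroup $GL_2\subset GL_n$. For a set $J$ of axes, a *$J$-word* is a bounded product of matrices $P\Theta$ and $P(\operatorname{Sym}^{m-1}g)P$, with each $g$ in the subgroup of an axis in $J$. Such words preserve the slices of $\Pi$ parallel to $J$. Call $J$ *mixing* if some $J$-word has all its minors nonzero on every slice. We prove by induction that every $J$ is mixing, ignoring axes of length $1$.

For one axis use $g=\exp\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. On each line it acts as the exponential of a tridiagonal matrix with positive off-diagonal entries. On every exterior power this generator has nonnegative entries and a connected graph, so all minors of its exponential are positive.

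Suppose that the proper subsets of $J$ are mixing, and let $X$ be a subset of a $J$-slice. A *move* consists of choosing $J'\subsetneq J$ and a cost, and replacing the part of $X$ in each $J'$-slice by the same number of cheapest points of that slice. Applying a mixing $J'$-word and then the diagonal matrices of the cost carries $\mathbf C^X$, in the limit, to the span of the new set.

It suffices to show that $O(1)$ moves carry $X$ to a set $X_0$ depending only on $|X|$. Indeed, if $|X'|=|X|$, there are then words $G,G'$ such that $G\mathbf C^X$ and $G'^{\mathsf T}\mathbf C^{X'}$ are both close to $\mathbf C^{X_0}$. Hence the $(X',X)$ minor of $G'G$ is nonzero. Both kinds of factor can equal $P$, so all words of bounded length lie in one connected analytic family. A general member has all these minors nonzero.

*Two axes.* Let the sides be $\asymp M$. Moves with linear costs turn $X$ into a Young diagram; we do this again after each step.

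Consider a rectangle with $p$ rows and $q$ columns, such that the corresponding rows of $X$ end within it. Let their lengths inside it be $\rho_0\ge\rho_1\ge\cdots$. For any real $a$, one move replaces the $j$th of these by the cyclic interval of length $\rho_j$ starting at $aj$ modulo $q$, and fixes the rest of $X$. To see this, take coordinates $(y,j)$ from the corner of the rectangle and use the cost $\{(y-aj)/q\}+2\lfloor y/q\rfloor$, where braces denote fractional part. Add two terms $\max(0,\ell)$ which vanish on the rows of the rectangle and increase steeply with $y$ on the other rows.

If $a=q/s$ for an integer $s$, then row $j$ meets column $y$ exactly when $\{y/q-j/s\}<\rho_j/q$. Among $s$ consecutive rows, the number meeting a given column lies between $s\rho_{\min}/q-1$ and $s\rho_{\max}/q+1$. The terms $\pm1$ may be dropped if $s=q$. Summing over such groups of rows, the column counts differ by at most $2p/s+2s$, and by at most $2q$ if $s=q$. We proceed in four steps.

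1. Use the whole slice, with $s=\lceil\sqrt M\rceil$. Afterwards all but $e=O(\sqrt M)$ rows are full or empty.
2. Use the strip formed by these $e$ rows, with rows and columns interchanged and $s=q=e$. Afterwards these rows have lengths in an interval $[x,x+2e]$. Moves commute with complementation when costs are negated. Passing to the rotated complement if necessary, we may thus assume that $x$ is at most half the width.
3. Use the part of the strip to the right of $x$, with $a=2e$. Before reduction modulo $q$ the intervals are disjoint and lie in $[0,2e^2)$, so each column is met $O(1)$ times. Now $X$ has $O(1)$ distinct row lengths.
4. Take consecutive rows of equal length $\rho$, use the full width, and put $a=\rho$. This lays the rows end to end and leaves at most one partial row. Two adjacent partial rows are merged in the same way.

After $O(1)$ applications of the last step there is at most one partial row, as required.

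*Axes $1,\dots,d$, with $d\ge3$.* First move within the hyperplanes $\beta_d=\text{const}$, using a lexicographic cost with $\beta_1$ most significant. In each such hyperplane, the counts on lines in direction $1$ now differ by at most $1$. Hence the counts in the $(1,d)$-planes differ by at most the length of side $d$. Move within these planes, again with $\beta_1$ most significant. All the layers $\beta_1=\text{const}$ are now full or empty, except for two adjacent layers $j$ and $j+1$.

Let $\iota\in[0,Q)$ be the lexicographic index within a layer. Move within the layers with cost $\iota-2\max(0,\iota+Q(\beta_1-j-1))$. This produces an initial segment in layer $j$ and a final segment in layer $j+1$. These two segments either are disjoint or cover a whole layer. A move in direction $1$ therefore leaves at most one partial layer, which a last move makes an initial segment. ◇

**Proposition 3.2:** *There is a multiple $k$ of $n$, depending only on $n$, with the following property. For each $e\ge1$ there is a smooth connected curve $B$ of genus $O(e)$ with a degree $k$ map $z:B\to\mathbf P^1$, whose fiber $\infty$ over infinity is reduced, such that the following holds.*

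*Given divisors $0\le\mathsf D_\beta\le e\infty$, $\beta\in\Delta$, whose total degree is divisible by $D$, there are bundles $\mathcal V,\mathcal L$ trivialized on $e\infty$, with $\deg\mathcal V=0$, such that the subsheaf of $\mathcal W(\mathcal V,\mathcal L)$ whose $\beta$th coordinate vanishes on $\mathsf D_\beta$ for all $\beta$ has no cohomology.*

**Proof:** Cover the real simplex by the relative interiors of finitely many real boxes. For large $m$ this gives $O(1)$ boxes with comparable sides covering $\Delta$, connected through overlaps of size $\asymp D$. For bounded $m$ use boxes of at most two points. Choose one $s$ for which Lemma 3.1 applies to all these boxes. Choose a multiple $\kappa>2s$ of $n$, and put $k=2\kappa$.

Let $\bar e$ be the mean of the numbers $\deg\mathsf D_\beta$, and put $\mu(\beta)=\bar e-\deg\mathsf D_\beta$. By passing partial sums through the overlaps along a spanning tree, write $\mu$ as a sum of integer functions of size $O(e)$, each supported on one box and having sum zero. Deal the positive and the negative units of each function cyclically into the same number, $O(e)$, of sets. This gives
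$$\mu=\sum_{j=1}^l(1_{X_j}-1_{Y_j}),\qquad X_j,Y_j\subset\Pi_j,\qquad |X_j|=|Y_j|,$$
where the $\Pi_j$ are among our boxes. Allowing empty sets, we take $l=O(e)$ to be a positive multiple of $\kappa$ independent of the $\mathsf D_\beta$.

Choose distinct $z_1,\dots,z_l\ne0,1$, and let $B_0$ be the smooth model of
$$u^\kappa=\prod_j(z-z_j),\qquad v^2=z(z-1).$$
It has genus $O(l)$ and is unramified over infinity. Over $z_j$ it has two points $p_j,p_j'$, each of ramification index $\kappa$.

On $B_0$ take $\mathcal V$ trivial and $\mathcal L$ general with $\chi(\mathcal L)=l+\bar e$. On the sections of $\bigoplus\mathcal L(-\mathsf D_\beta)$ impose, for each $j$, the $D$ conditions
$$f_\beta(p_j)=0\quad(\beta\in X_j),\qquad f_\beta(p_j')=0\quad(\beta\notin Y_j).$$
The $\beta$th summand receives $l+\mu(\beta)=\chi(\mathcal L(-\mathsf D_\beta))$ conditions. Since $\mathcal L$ is general, this is a nonsingular square system.

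For one $j$ at a time, we replace the $j$th group of conditions by $f(p_j')=T_jf(p_j)$, with $T_j\in\mathcal T_s$. Drop the conditions of that group which are indexed by $\Pi_j$. The solutions then embed as a subspace of half the dimension in $\mathbf C^{\Pi_j}\oplus\mathbf C^{\Pi_j}$. The diagonal tori and scalars at $p_j$ and $p_j'$ act with distinct weights, so they degenerate this subspace to a coordinate subspace. The graph of the matrix of Lemma 3.1 meets every coordinate subspace of this dimension trivially. Hence a translate of that matrix by the two tori keeps the system nonsingular.

By openness, the $T_j$ may be taken to be actual transfer matrices. Attaching the handles to $B_0$ gives a nodal curve with a sheaf of the required kind that has no cohomology. The existence of such bundles is an open condition on the pointed curves underlying the handles, whose moduli space is irreducible. So one choice of these curves serves for all the finitely many families $(\mathsf D_\beta)$.

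Each handle has a function $g$ whose only poles are of order $\kappa$ at its two marked points. At the nodes choose coordinates with $z-z_j=x^\kappa$ and $g=y^{-\kappa}$. Smooth the nodes by $xy=\epsilon$, and extend $z$ over the handle by $z_j+\epsilon^\kappa g$. The bundles extend, and for small $\epsilon$ semicontinuity gives the result. ◇

## 4. Applying the Curves

### 4.1. Columns

Fix $k$ as in Proposition 3.2, and put
$$U_k=\{\alpha\in\mathbf N^{n-1}:\alpha_1+k(\alpha_2+\cdots+\alpha_{n-1})<km\}.$$
The *row* of $S\subset\mathbf Z^n$ at $\alpha$ is the fiber of $S$ over $\alpha$, and $\ell(\alpha)$ denotes its cardinality.

Let $U$ be $U_k$ or a box with sides $\asymp m$, and let $1\le E=o(r)$. Let $\lambda$ be an affine function with $\lambda\asymp rm$ on $U$, whose slopes are $O(E)$ and are multiples of $k^{3n}$. A row is *regular* if $\alpha\in U$ and $\ell=\lambda+O(E)$, or if $\alpha\notin U$ and $\ell=0$. We call $S$ a *column* over $U$ if every irregular row lies within $O(1)$ of the boundary of $U$ and is of one of two kinds:

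- *short*: $\alpha\in U$ and $\lambda-O(Em)\le\ell\le\lambda$;
- *extra*: $\alpha\notin U$ and $\ell=O(Em)$.

**Lemma 4.1:** *A column over $U_k$ degenerates to a set whose rows vanish outside $U_k$ and are intervals $[0,\ell(\alpha))$ on $U_k$, with*
$$\Big|\ell(\alpha)-\ell_0+\sum s_i\alpha_i\Big|\le E_1.$$
*Here $E_1$ and the $s_i$ are integers of size $O(E)$. Moreover, $s_1$ can be made to exceed any fixed multiple of $E$ without changing $E_1$.*

**Proof:** For an axis $i$ and an integer $c$, consider the following operation. Compress the rows, shift the row at $\alpha$ by $c\alpha_i$, compress along axis $i$, and compress the rows again. We always take $c$ divisible by $k^{3n}$, with $|c|/E$ bounded but large compared with all previous constants.

On a line in direction $i$, let $j=0,\dots,M-1$ be the points of $U_k$. The new $j$th row counts the integers lying in more than $j$ of the intervals $[cj',cj'+\ell_{j'})$. If all rows of the line are regular, the new lengths are
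$$\ell_j+|c|(M-1-2j)\quad(c<0),\qquad \ell_{M-1-j}+c(M-1-2j)\quad(c>0).\tag{1}$$
Up to $O(1)$, $M$ is an affine function of the other coordinates with slopes in $\frac1k\mathbf Z$. So these rows are regular for a new $\lambda$. Its slopes remain integral during the fewer than $3n$ operations used below.

In general, the intervals on a line that come from $U_k$ overlap in length $\lambda-O(Em)$. The extra intervals have a union of length $O(Em)$. On a line meeting $U_k$ there are $O(1)$ extra intervals, each starting within $O(E)$ of the start of an interval from $U_k$. Altering $O(1)$ intervals changes the covering multiplicity by $O(1)$. It follows that the bounds on short and extra rows persist. It also follows that, if a line has only $O(1)$ irregular rows, then afterwards they all have $j\ge M-O(1)$.

We make three passes through the axes $1,\dots,n-1$. After the first pass, all nonempty rows have $\alpha\ge0$, and all irregular rows lie within $O(1)$ of the slanted facet of $U_k$. Both properties persist.

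In the second pass take $c<0$, so large that the extra rows have length at most $|c|m/2n$. An integer in an extra interval then lies in at most $2\lceil m/2n\rceil-1$ intervals altogether. Hence the new extra rows have $\alpha_i<m/n$, and they occur only on lines that already had an extra row. At the end of the pass an extra row would have all its coordinates in $[0,m/n)$, and so would lie in $U_k$. Thus none remains.

In the third pass take $c>0$, so large that the missing parts of short rows have length at most $cm/2n$. The right endpoints of the full intervals increase by at least $c/2$ at each step, and only the last $O(1)$ rows can be short. So a missing integer lies in at most $m/n+O(1)$ full intervals, and the new short rows have $\alpha_i\le m/n+O(1)$. At the end of the pass a short row satisfies this bound for every $i$ while lying near the slanted facet. This forces $m=O(1)$, in which case short rows are regular anyway.

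Finally, for $i=1$ the function $M$ is exactly affine. By (1), one more operation with $c<0$ increases $s_1$ by $2|c|$ and leaves the errors unchanged. ◇

**Proposition 4.2:** *A column over $U_k$ with $rN$ points, where $n$ divides $r$, is perfect for $r$.*

**Proof:** Apply Lemma 4.1, and take $B$ from Proposition 3.2 with $e=2E_1$. We may assume $s_1>2g(B)+1$. By Riemann–Roch there is a function $t_1$ on $B$ with polar divisor $s_1\infty$ such that $t_1/z^{s_1}$ separates the $k$ points of $\infty$. Its minimal polynomial $y(z,t_1)$ is monic of degree $k$ in $t_1$, and has weighted degree $ks_1$ for the weights $1,s_1$. It defines an integral curve $B'$ on a Hirzebruch surface. This curve has normalization $B$ and arithmetic genus $O(E)$, and it is smooth along $\infty$.

The polynomials of degree less than $kM$ in $t_1$ and of weighted degree at most $x$ form the space
$$\bigoplus_{j<M}y^jH^0\big(B',\mathcal O((x-jks_1)\infty)\big).$$
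Rescale $y$ to zero. Our column then degenerates to the space $V^0$ of sections of $\mathcal W(\mathcal V,\mathcal L)$ whose restriction to $e\infty$ lies in a certain subspace $Q=\bigoplus_{\beta\in\Delta}Q_\beta$. Here
$$\mathcal V=\mathcal O\oplus\mathcal O(-ks_1\infty)\oplus\bigoplus_{i\ge2}\mathcal O(-s_i\infty),\qquad\mathcal L=\mathcal O((\ell_0+E_1-1)\infty).$$
The summands of $\mathcal W$ have degree $\asymp rm$, so $\chi(\mathcal W)-\operatorname{codim}Q=rN$.

We regard $V^0$ as a linear system on $\mathbf P(\mathcal V)$. Let $\zeta$ be a local coordinate on $B'$ and let $t$ denote the fiber coordinates. A section has multiplicity at least $m$ at $(0,t^0)$ exactly when it lies in $\zeta\operatorname{Sym}^{m-1}\langle\zeta,t-t^0\rangle$. Thus fat points over distinct smooth points $p_1,\dots,p_r$ replace $\mathcal W$ by $\mathcal W(\mathcal V',\mathcal L(-\sum p_j))$, where $\mathcal V'\subset\mathcal V$ is the corresponding elementary modification.

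Consider all pairs $(\mathcal V_1,\mathcal L_1)$ on $B'$ of degrees $\deg\mathcal V-r$ and $\deg\mathcal L-r$, together with identifications with $(\mathcal V,\mathcal L)$ on $e\infty$. They form an irreducible family. Call a pair *good* if no nonzero section of $\mathcal W(\mathcal V_1,\mathcal L_1)$ restricts into $Q$. This is an open condition. We must find a good pair that comes from fat points.

*Good pairs exist.* Since $n$ divides $\deg\mathcal V-r$, the number $\operatorname{codim}Q=\chi(\mathcal W(\mathcal V_1,\mathcal L_1))$ is divisible by $D$. Changing the identification for $\mathcal L_1$ multiplies $Q$ by a unit of $\mathcal O_{e\infty}$. By Borel's fixed point theorem, the closure of this orbit of $Q$ contains a fixed point. By openness it is enough to treat the fixed point. There each $Q_\beta$ is an ideal, and so is given by a divisor $\mathsf D_\beta\le e\infty$.

Proposition 3.2 now supplies a pair on $B$. Replacing it by $(\mathcal V_1\otimes\mathcal M,\mathcal L_1\otimes\mathcal M^{1-m})$, for a line bundle $\mathcal M$, does not change $\mathcal W$. In this way we give $\mathcal V_1$ the required degree, and $\chi(\mathcal L_1)$ is then correct as well. The bundle $\mathcal V_1$ is the pullback of a bundle on $B'$. The direct image of $\mathcal L_1$ is a flat limit of line bundles, as is every torsion-free rank one sheaf on an integral projective curve in a smooth surface [AIK]. Semicontinuity gives a good pair on $B'$.

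*Some good pair comes from fat points.* Fix a large constant $C$. We may assume that $H^1(\mathcal Hom(\mathcal V_1,\mathcal V)\otimes\mathcal F)=0$ for all torsion-free $\mathcal F$ of rank one with $\chi(\mathcal F)\ge-CE$. Indeed, this condition is open. Since $E=o(r)$, it holds when $\mathcal V_1$ is a sum of line bundles of equal degree.

The line bundles of degree zero trivialized on $e\infty$ form a divisible group. Twisting by such an $\mathcal M$ as above, we can therefore arrange that
$$\mathcal L_1\otimes\mathcal L^{-1}\cong\det\mathcal V_1\otimes(\det\mathcal V)^{-1},$$
compatibly with the identifications on $e\infty$. By the vanishing and Bertini's argument, a general homomorphism $\mathcal V_1\to\mathcal V$ extending the identification on $e\infty$ is invertible at the singular points, and its determinant has $r$ simple zeros $p_j$. Then $\mathcal V_1$ is an elementary modification of $\mathcal V$ at the $p_j$, and $\mathcal L_1=\mathcal L(-\sum p_j)$. Hence $V^0$ is perfect. ◇

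### 4.2. Simplices

**Theorem 4.3:** *Let $S$ be $\tau$-near a tame simplex, with $\tau=o(r^{1/n})$ and $|S|=rN$. Then $S$ is perfect for $r$.*

**Proof:** Enlarging $\tau$ by a bounded factor, we may assume that the simplex has volume $rN$. Write $r=(n+1)^nv_1+(n+2)^nv_2$ with $v_1,v_2\asymp r$, and divide the simplex in this proportion along the first edge of its flag. Moving the cut by $O(\tau)$ gives the two parts of $S$ exactly proportional cardinalities. So we may assume $r=a^nv$, with $a\in\{n+1,n+2\}$.

Put
$$M_1=k(m+n-2),\qquad (M_2,\dots,M_{n-1})=(m,\dots,m+n-3).$$
Choose $K\asymp r^{1/n}$, small enough for Lemma 2.2 and divisible by a sufficiently divisible fixed integer. By that lemma we may take the simplex to be $a\Sigma(b,KM_1,\dots,KM_{n-1})$. In rescaled coordinates it is $\{x\ge0,\ \sum x_i\le a\}$. The unit cube in these coordinates has actual volume $n!\,vN$.

*Reduction to a box.* For each $i$ in turn we remove the part $P_i$ of the simplex where $x_i\ge1$ and $x_j\le1$ for $j<i$. Order the coordinates with $x_i$ first. The hyperplanes on which a sum of consecutive coordinates is an integer cut $P_i$ into tame simplices of volume $vN$. Their flags are the coordinate flag beginning with the $x_i$-axis. Let $r_i$ be $v$ times their number.

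Choose $\epsilon=o(1/m)$ with $\eta+\tau/h=o(\epsilon)$, where $\eta$ is as in Proposition 2.3. The two maps
$$x_i\mapsto x_i\mp(\epsilon/a)\big(a-\textstyle\sum x_j\big)$$
preserve the flag and multiply volumes by $1\pm\epsilon/a$. The first image of $P_i$ lies in the region $x_i\ge1-\epsilon$. The second contains the part of $P_i$ where $x_i\ge1+\epsilon$.

Dilate these images by $1\mp O(\tau/h)$ to allow for the irregular boundary of $S$. Proposition 2.3 and Lemma 2.1(b) then show that $S\cap\{x_i\ge1-\epsilon\}$ is surjective for $r_i$, and that $S\cap\{x_i\ge1+\epsilon\}$ is injective for $r_i$. Apply Lemma 2.1(c) with a small perturbation of $x_i$. The set $T$ has $r_iN$ elements and lies between these two sets, and we may remove it. The new $\tau$ is $O(\epsilon h)=o(K)$.

After $n$ steps we are left with $n!\,vN$ points, $\tau$-near the box with sides $b,KM_1,\dots,KM_{n-1}$.

*Reduction to a column.* For each $i$, compress in the $(u_0,\alpha_i)$-plane along the lines $Ku_0+\alpha_i=\text{const}$, take $Ku_0+\alpha_i$ as the new $u_0$, and compress the rows. Since $S$ lies between two boxes, it suffices to follow a rectangle having $KM_i+O(\tau)$ rows of length $f$.

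Split its rows into classes modulo $K$. A class with $M'$ rows contributes $f+M'-1-2j$ to the new $j$th row, for $j<\min(f,M')$. We have $M'=M_i$, except for $O(\tau)$ classes in which $M'=M_i\pm1$. After all $n-1$ steps we therefore have a column over $U=\prod[0,M_i)$, with $E=\tau K^{n-1}=o(r)$. Its slopes are multiples of $K$ of size $O(K^{n-1})$.

*Reduction to columns over $U_k$.* The box with sides $m,\dots,m+n-3$ is a stack of $(n-2)!$ tiles. Over each tile, divide $[0,M_1)$ into $n-1$ intervals of lengths $k\gamma_v$. Thus successive cuts divide $U$ into $(n-1)!$ copies of $U_k$, each with $kD$ points.

The centroid of each copy differs from that of $U$ by $m$ times a fixed rational vector, up to $O(1)$. Also $mD=nN+O(D)$. By the divisibility of $K$, the part of $S$ belonging to each copy thus has $r'N+O(ED)$ points. Here the integers $r'\asymp r$ are multiples of $n$, and their sum is $n!\,v$.

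On either side of each cut, the adjacent lattice layer contains $\asymp m^{n-2}$ rows of length $\asymp rm$. Tilt the cut slightly in the $u_0$ direction, so that the $O(ED)$ points of such a layer with smallest $u_0$ change sides. This makes the counts exact, and it moves only points with $u_0=O(Em)$. Each part is now a column over $U_k$ with $r'N$ points. Proposition 4.2 and Lemma 2.1(b) finish the proof. ◇

## 5. Results for Differential Forms

Let $H$ be a vector space of dimension $R$, with $2\le R\le n$. Let $H_0,\dots,H_R\subset H$ be in general position, and either all hyperplanes or all lines. Let $\Sigma$ be a simplex with vertices $v_0,\dots,v_n$, barycentric coordinates $b_i$ and facets $F_i=\{b_i=0\}$. We assume that $\Sigma/h$ converges to an $n$-simplex. We also assume that all faces of $v_0\cdots v_R$, and the faces $v_0\cdots v_j$ for $j>R$, are parallel to fixed rational subspaces.

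A space $V=\bigoplus_{u\in\mathbf Z^n}x^uV_u$, with $V_u\subset H$, is *admissible* if $\dim V=RrN$ and the following hold for some $\tau=o(r^{1/2n})$.

1. Farther than $\tau$ from $\partial\Sigma$, we have $V_u=H$ inside $\Sigma$ and $V_u=0$ outside.
2. Apart from $O(1)$ *special* exponents within $\tau$ of $\partial\Sigma$, each $V_u\ne0,H$ is an intersection of some of those $H_i$ for which $u$ is within $\tau$ of $F_i$.
3. After positions are divided by $h$ and masses by $h^{n-1}$, the set $\{u:V_u=H_i\}$ converges to the uniform measure on $F_i$ of mass $w_i=w(1-e_i)$. Here $w>0$, $e_i>0$ and $\sum e_i=1$.

For the induction we allow one special exponent to be *free*. At such an exponent, $V_u$ ranges over the subspaces of a given dimension lying between two fixed subspaces $H'\subset H''$. The interpolation determinant at a set $Z$ of $r$ points is then a linear form $\omega_Z$ on an exterior power of $H''/H'$.

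**Proposition 5.1:** *An admissible space is perfect for $r$. If one exponent is free, some limit of scalar multiples of the forms $\omega_Z$ is nonzero and decomposable.*

Both cases of the proof use the following degeneration. Divide the points into groups of sizes $r_j$. Choose affine functions $\phi_j$ and numbers $c_j>0$. Translate group $j$ as in Lemma 2.1(b), split $H$ as $H_j\oplus H/H_j$ there, and multiply the second component by $\epsilon^{-c_j}$. The conditions fall into *blocks* $(j,+)$ and $(j,-)$, with values in $H_j$ and $H/H_j$. On these blocks, $x^u$ acquires a power of $\epsilon$ whose exponent we call the *price*:
$$\psi_{j+}(u)=\phi_j(u),\qquad\psi_{j-}(u)=\phi_j(u)-c_j.$$
As $\epsilon\to0$, a rescaled vector survives only in the cheapest blocks on which it is nonzero. We shall choose the prices so that each block receives exactly as many vectors as it has conditions.

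To count vectors, fix $L$ with $\tau=o(L)$ and $L=o(r^{1/2n})$. Tilt each cutting hyperplane by $L\xi/h$, where $\xi$ is a fixed general linear form. Then, for every fixed nonzero integer, $h$ times the distance of that multiple of the slope vector from the integer lattice tends to infinity.

By Weyl's criterion, lattice points in slabs of width $O(L)$ along a cut may now be counted by volume, with error $o(h^{n-1})$. They are equidistributed along the cut to the same accuracy. This remains true after further tilts of size $O(1/h)$. Exponents within $O(L)$ of a face of codimension two number $O(L^2h^{n-2})=o(h^{n-1})$.

### 5.1. Rank Two

**Proof of Proposition 5.1 for $R=2$:** In dimension at most two every exterior form is decomposable, so we need only prove that $V$ is perfect.

Choose $f_0,f_1,f_2$ proportional to $1/e_0,1/e_1,1/e_2$ with sum $1$, and integers $r_j=f_jr+O(1)$ with sum $r$. Begin with $\phi_j=hrb_j/r_j$. The cell of $\Sigma$ on which $\phi_j$ is smallest is a tame simplex containing $F_j$, with volume fraction $r_j/r$. Along the cut between cells $j$ and $j'$, the volume per unit of $\phi_j-\phi_{j'}$ is $(\kappa f_jf_{j'}+o(1))h^{n-1}$, for a constant $\kappa>0$. Add the tilts, and then an arbitrarily small generic perturbation.

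Consider the following transportation problem. Each exponent $u$ chooses $\dim V_u$ distinct blocks, the block $(j,-)$ being forbidden if $V_u=H_j$. Each block $(j,\pm)$ must be chosen $r_jN$ times. The sum of the corresponding values $\phi_j(u)$ is to be minimized. The dual variables are the six constant terms of the prices.

For positive $c_j$, let every exponent choose its cheapest allowed blocks. The count for $(j,-)$ then exceeds that for $(j,+)$ by
$$\Big(\sum_{j'\ne j}\kappa f_jf_{j'}(c_j+c_{j'})-w_j+o(1)\Big)h^{n-1}.$$
Now $f_jf_{j'}$ is proportional to $e_{j''}$, where $j''$ is the third index. So the leading term vanishes for all $j$ when the $c_j$ have a suitable common positive value. Constants of size $O(L)$ in the $\phi_j$ also make the three cell totals correct to leading order.

Near this choice, the six counts divided by $h^{n-1}$ depend affinely on the dual variables, up to $o(1)$. The linear part is the weighted Laplacian of the hexagon joining $(j,+)$ to $(j',-)$ for $j\ne j'$. It is definite modulo constants. By concavity, the dual problem therefore has optimal solutions, all within $o(1)$ of our choice modulo constants. In particular they have $c_j>0$. The transportation problem thus has an optimum, and its optimal vertices are integral.

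We claim that the optimum is unique. Since $c_j>0$, every optimal choice has the following property.

> $(*)$ If $u$ chooses $(j,+)$, then $\psi_{j'-}(u)\ge\psi_{j+}(u)$ for $j'\ne j$.

Two integral optima would differ along a simple cycle of blocks and exponents, in which each exponent has equal prices at its two neighbors. By $(*)$, two consecutive blocks cannot both have sign $+$, and they cannot belong to the same cell. The cycle has total cost zero. Because the perturbation was generic, the signed sum of the exponents incident with each cell must vanish. Hence the cycle visits both blocks of any cell that it meets. The only possibility is
$$(0,+),\ u_1,\ (1,-),\ u_2,\ (2,+),\ u_3,\ (0,-),\ u_4,\ (1,+),\ u_5,\ (2,-),\ u_6,$$
with $u_1+u_4=u_2+u_5=u_3+u_6$. Call this common sum $2y$. The equalities of prices show that $\psi_{j+}(y)+\psi_{j-}(y)$ is independent of $j$. Applying $(*)$ at $u_1$ and $u_4$ gives
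$$2\psi_{2-}(y)\ge\psi_{0+}(u_1)+\psi_{0-}(u_4)=\psi_{2+}(y)+\psi_{2-}(y).$$
This contradicts $c_2>0$ and proves the claim.

By strict complementarity, some optimal prices give every exponent a unique cheapest choice. The limit matrix is then the direct sum of six scalar problems. Each has $r_jN$ monomials and is $O(L)$-near its cell, so Theorem 4.3 applies. ◇

### 5.2. Higher Rank

**Proof of Proposition 5.1 for $R\ge3$:** We use induction on $R$. Put
$$e=e_0+e_1,\qquad f_0=e_1/e,\qquad f_1=e_0/e,$$
and take integers $r_j=f_jr+O(1)$ with sum $r$. The hyperplane $b_0/r_0=b_1/r_1$ cuts $\Sigma$ into two simplices. Cell $j$ contains $F_j$ and has volume fraction $r_j/r$. Each cell satisfies our assumptions on faces for rank $R-1$, if its new vertex is placed directly after the remaining ones among $v_0,\dots,v_R$.

Let $\lambda$ be an affine equation of the cut, negative on cell $0$, scaled so that a slab of unit height has volume asymptotic to $h^{n-1}$. Tilt it about the centroid $u^c$ of the cut. The special exponents lie at distance $\asymp h$ from $u^c$, so for general $\xi$ we have $|\lambda|/\tau\to\infty$ at each of them.

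Split each $V_u$, compatibly with $H_0$ and $H_1$, as $\bigoplus V_u^{\sigma\sigma'}$. Here $\sigma=+$ for the summands in $H_0$, and $\sigma'=+$ for those in $H_1$. Take $\phi_0-\phi_1=\lambda-\vartheta_{++}$. Then $V_u^{\sigma\sigma'}$ goes to block $(0,\sigma)$ if $\lambda(u)<\vartheta_{\sigma\sigma'}$, and to block $(1,\sigma')$ if $\lambda(u)>\vartheta_{\sigma\sigma'}$, where
$$\vartheta_{-+}=\vartheta_{++}+c_0,\qquad\vartheta_{+-}=\vartheta_{++}-c_1,\qquad\vartheta_{--}=\vartheta_{+-}+\vartheta_{-+}-\vartheta_{++}.\tag{2}$$

*Approximate counts.* Put $w^*=\sum_{i\ge2}w_i=w(R-2+e)$. The following are the dimensions received by the blocks, divided by $h^{n-1}$, up to $o(1)$.

In the hyperplane case, let $Ph^{n-1}$ count the exponents with $V_u\ne0$ and $\lambda<\vartheta_{++}$. Then
$$(0,+):\ (R-1)P-c_1-f_0w^*,\qquad(0,-):\ P+c_0-w_0.$$
In the line case, define $P$ using $\vartheta_{--}$ instead. Then
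$$(0,+):\ P-c_0-f_0w^*,\qquad(0,-):\ (R-1)(P-w_0)+c_1-(R-2)f_0w^*.$$
In both cases the two dimensions are proportional to the ranks of the blocks when
$$c_0=f_1w(1-e),\qquad c_1=f_0w(1-e).$$
By symmetry the same is true in cell $1$. A choice of $\vartheta_{++}=O(\tau)$ now makes all four dimensions correct up to $o(h^{n-1})$. Call the resulting thresholds $\vartheta^0_{\sigma\sigma'}$.

*Exact counts.* List the exponents with multiplicity $\dim V_u^{\sigma\sigma'}$, in increasing order of $\lambda$, and send the first $n_{\sigma\sigma'}$ entries to cell $0$. Exactness of the four dimensions prescribes the three sums
$$n_{++}+n_{+-},\qquad n_{-+}+n_{--},\qquad n_{+-}+n_{--}.$$
In the line case the $++$ list is empty. The other three numbers are then determined, and they correspond to thresholds $\vartheta^0_{\sigma\sigma'}+o(1)$.

In the hyperplane case, a nonspecial exponent can enter the $--$ list only if $V_u=H_2\cap\cdots\cap H_R$. This list therefore has length $o(h^{n-1})$. Each value of $s=n_{--}$ determines the other three numbers, and their thresholds are again $\vartheta^0_{\sigma\sigma'}+o(1)$. It remains to satisfy the last relation in (2).

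The sum of $\lambda$ over the entries sent to cell $0$ is a convex function of $s$. Its increment is the sum of the first unsent heights in the $++$ and $--$ lists, minus the sum of the last sent heights in the other two lists. If the minimizer is unique, the increments on its two sides have strictly opposite signs. We can then satisfy (2) with each threshold in the relative interior of the interval between the last sent and the first unsent height.

To obtain a unique minimizer, put $b=b_2+\cdots+b_R$ and consider
$$\lambda_t=\lambda+t\,(b-b(u^c)),\qquad 0\le t\le1.$$
This tilt has mean zero on the cut, so the same $\vartheta^0$ serve for every $t$. Suppose that for every $t$ two consecutive values $s,s+1$ are minimizers. Let $\vartheta(t)$ be the height of entry $s+1$ in the $--$ list.

The value $\vartheta(t)$ does not depend on the choice of such an $s$, because all four terms of the increment are monotone in $s$. It follows that $\vartheta$ is continuous. The increment vanishes, so $\vartheta(t)=\vartheta^0_{--}+o(1)$ uniformly in $t$. In particular, $\vartheta(t)$ is always the height of a nonspecial exponent. Such an exponent has $b=o(1)$, while $b(u^c)=(R-1)/n$. Thus $\vartheta$ is piecewise linear, with all slopes equal to $-(R-1)/n+o(1)$. This is a contradiction.

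Hence some $t$ gives a unique minimizer. In either case, a last small perturbation makes the heights of distinct exponents distinct.

*The limit.* We now have prices giving exact counts, with at most one tie. A tie occurs when a threshold falls within a summand $G$ of dimension greater than one. This summand is of type $++$ in the hyperplane case and of type $--$ in the line case. It is shared by the two blocks of rank $R-1$.

The two blocks of rank one are perfect by Theorem 4.3. Consider the block of rank $R-1$ in cell $0$. It carries the subspaces $H_i\cap H_0$, or the images of the $H_i$ in $H/H_0$, for $1\le i\le R$. The first of these occupies a slab of height $c_1$ along the cut. The others have masses $f_0w_i$. This block therefore satisfies the conditions of admissibility, with $\tau$ replaced by $O(L)$, with $w$ replaced by $f_0w$, and with parameters $(e,e_2,\dots,e_R)$. The tied exponent becomes special. The same holds in cell $1$.

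The free exponent, if there is one, goes entirely to one cell, say cell $0$. Expand the limit determinant along $G$. It becomes a contraction of two exterior forms on $G$, one from each block of rank $R-1$, and these depend on disjoint groups of points. Apply the induction hypothesis in cell $1$, with the tied exponent free. This gives a nonzero decomposable limit of the form from cell $1$. Contraction with it amounts to prescribing a subspace of $G$ in cell $0$.

Now apply the induction hypothesis in cell $0$, with this subspace prescribed and the original exponent free. We obtain a nonzero decomposable form. Passing from $V_u$ to $V_u\cap H_0$ and $V_u/(V_u\cap H_0)$ changes that form only by pullback along a quotient map, or by exterior multiplication with a linear form defining $H_0$. The resulting limit of multiples of $\omega_Z$ is therefore nonzero and decomposable. With no free exponent, this says that $V$ is perfect. ◇

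### 5.3. Proofs of the Main Results

**Proof of Theorem 1.2:** Let $H=\{c\in\mathbf C^{n+1}:\sum c_i=0\}$ and $H_i=\{c\in H:c_i=0\}$. In terms of the logarithmic differentials $dx_i/x_i$,
$$H^0(\Omega^p(d))=\bigoplus_{u\in\mathbf N^{n+1},\ |u|=d}x^u\ {\bigwedge}^p\Big(\bigcap_{u_i=0}H_i\Big).$$
Multiplication by a linear form that vanishes at no $p_j$ shows that injectivity passes to lower degrees and surjectivity to higher degrees. So we need only consider the largest $d$ with $h^0(\Omega^p(d))\le\binom nprN$, and its successor.

In these two degrees the dimension differs from $\binom nprN$ by $O(h^{n-1})$. Make it exact by adding summands $x^u\bigwedge^pH$ just outside the simplex in the first degree, and by deleting such summands just inside it in the second. This can be done within distance $O(1)$ of the boundary, using at most one partial summand.

For $p=0$ the resulting space is perfect by Theorem 4.3. For $p=1$ it is admissible with the hyperplanes $H_i$. For $p=n-1$ it is admissible with the lines $\bigwedge^{n-1}H_i$. In both cases $e_i=1/(n+1)$, and Proposition 5.1 applies. Thus restriction to $Z$ is injective in the first degree and surjective in the second. No sequence of counterexamples with $r\to\infty$ exists, which proves the theorem. ◇

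**Proof of Theorem 1.1 and Corollary 1.3:** Part (a) is the case $p=0$. By the Euler sequence, $\ker\mu_t=H^0(\Omega^1(t+1)\otimes\mathcal I_Z)$, and $\operatorname{coker}\mu_t$ embeds in $H^1(\Omega^1(t+1)\otimes\mathcal I_Z)$. Since $H^1(\Omega^1(t+1))=0$, the case $p=1$ shows that one of these groups vanishes. This proves (b).

By (a) we have $H^1(\mathcal I_Z(\delta))=0$. Hence $I$ is $(\delta+1)$-regular, and its resolution has the stated form. The Koszul complex gives
$$a_p=h^0(\Omega^p(\delta+p)\otimes\mathcal I_Z),\qquad b_{p-1}=h^1(\Omega^p(\delta+p)\otimes\mathcal I_Z).$$
Theorem 1.2 now shows that $a_pb_{p-1}=0$ for $p=1$ and $p=n-1$. The Hilbert function determines $a_0$, $b_{n-1}$ and the differences $a_p-b_{p-1}$, and the corollary follows. ◇

## References

[AH] Alexander, J. and Hirschowitz, A. *An asymptotic vanishing theorem for generic unions of multiple points*, Invent. Math. 140 (2000), 303–325.

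[AIK] Altman, A., Iarrobino, A. and Kleiman, S. *Irreducibility of the compactified Jacobian*, in: Real and Complex Singularities (Oslo, 1976), Sijthoff and Noordhoff, 1977, 1–12.

[BI] Ballico, E. and Idà, M. *On the minimal free resolution for fat point schemes of multiplicity at most 3 in $\mathbf P^2$*, arXiv:0710.1588.

[CM] Ciliberto, C. and Miranda, R. *Degenerations of planar linear systems*, J. Reine Angew. Math. 501 (1998), 191–220.

[D] Dumnicki, M. *Cutting diagram method for systems of plane curves with base points*, Ann. Polon. Math. 90 (2007), 131–143.

[E] Evain, L. *Computing limit linear series with infinitesimal methods*, Ann. Inst. Fourier 57 (2007), 1947–1974.

[H] Harbourne, B. *The ideal generation problem for fat points*, arXiv:alg-geom/9703035.

[HHF] Harbourne, B., Holay, S. and Fitchett, S. *Resolutions of ideals of uniform fat point subschemes of $\mathbf P^2$*, arXiv:math/9906130.

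[HS] Hirschowitz, A. and Simpson, C. *La résolution minimale de l'idéal d'un arrangement général d'un grand nombre de points dans $\mathbf P^n$*, Invent. Math. 126 (1996), 467–503.

[I] Iarrobino, A. *Inverse system of a symbolic power III: thin algebras and fat points*, Compositio Math. 108 (1997), 319–356.

[LU] Laface, A. and Ugaglia, L. *Maximal multipoint Seshadri constants and non-polyhedral nef cones*, arXiv:2612.07738.

[O1] OpenAI. *Nagata's conjecture for plane curves*, preprint, github.com/openai/math, 2026.

[O2] OpenAI. *Maximal multipoint Seshadri constants in higher dimensions*, preprint, github.com/openai/math, 2026.

[P] Petrakiev, I. *Homogeneous interpolation and some continued fractions*, Trans. Amer. Math. Soc. Ser. B 1 (2014), 23–44.

[T] Tevelev, J. *On OpenAI's proof of the Nagata conjecture*, arXiv:2610.30050.
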